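\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{bthm}{Theorem}
\newtheorem{bcor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}

\begin{document}

\title[Stable cohomology of moduli of one-dimensional sheaves]{On the stable cohomology of moduli spaces of one-dimensional sheaves on arbitrary surfaces}
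\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, on every smooth complex projective surface, the rational cohomology of the moduli stack of semistable one-dimensional sheaves in a range of degrees that grows linearly with the positivity of the determinant. In this range it is freely generated by tautological classes. When semistability and stability coincide, it follows that the Betti numbers of the moduli spaces stabilize to those of the Hilbert schemes of points. This is the rank zero analogue of the Coskun--Woolf conjecture. No irreducibility is assumed, and the result covers surfaces of general type whose moduli spaces are not even equidimensional.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective surface with Betti numbers $b_i$. The topology of a single moduli space of sheaves on $S$ is usually hard to describe, but it is expected to become simple when the numerical invariants grow. The model is the Hilbert scheme of points $S^{[n]}$. By G\"ottsche's formula \cite{go}, the number $b_k(S^{[n]})$ is independent of $n$ for $n\ge k$, and its stable value $b_k^\infty(S)$ is given by
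\begin{equation}\label{stable}
\sum_{k\ge0}b_k^\infty(S)z^k=(1-z^2)\prod_{i\ge1}\frac{(1+z^{2i-1})^{b_1}(1+z^{2i+1})^{b_1}}{(1-z^{2i})^{b_2+2}}.
\end{equation}
Coskun and Woolf \cite{cw} conjectured that, as the discriminant tends to infinity, moduli spaces of sheaves of any positive rank have the same stable Betti numbers as those of rank one.

We study the corresponding problem in rank zero. Given an ample divisor $H$, a line bundle $L$ and an integer $\chi$, let $\fM(L,\chi)$ be the stack of $H$-semistable one-dimensional sheaves $F$ with $\det F\cong L$ and $\chi(F)=\chi$, and let $M(L,\chi)$ be its projective moduli space. The question is whether $b_k(M(L,\chi))=b^\infty_k(S)$ once $L$ is positive enough. This is known on $\PP^2$ by work of Yuan \cite{yu}, and Pi and Shen \cite{ps} found free tautological generators there in low degrees. For del Pezzo surfaces it is a theorem of Pi, Shen, Si and Zhang \cite{pssz}. The most general result we are aware of is due to Si and Zhang \cite{sz}, who prove stabilization of the intersection Betti numbers under the assumption that the moduli space is irreducible.

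These results rely on the sheaves with non-integral support forming a small part of the moduli space. On a surface of general type this can fail badly. For instance, on a surface of degree at least six in $\PP^3$, vector bundles on a plane section have far more moduli than line bundles on smooth curves of the same class (see Section \ref{hyp}). We will see that such components have no effect on the cohomology in low degrees.

To state the result, fix a homogeneous basis of $H_*(S,\QQ)$. Let $\TT$ be the free graded-commutative $\QQ$-algebra on symbols $x_{i,\gamma}$ of degree $2i-\dim\gamma$, where $\gamma$ is in the basis and either $i\ge2$ and $2i>\dim\gamma$, or $i=1$ and $\dim\gamma=0$. A family $\cF$ of one-dimensional sheaves over a base $B$ defines the \emph{tautological homomorphism}
$$\kappa_{\cF}:\TT\to H^*(B,\QQ),\qquad x_{i,\gamma}\mapsto \ch_i(\cF)/\gamma .$$
Recall that $L$ is \emph{$\ell$-very ample} if $H^0(L)\to H^0(L|_Z)$ is surjective for all subschemes $Z$ of length $\ell+1$. We call $L$ \emph{$c$-connected} if $C_1\cdot C_2\ge c$ whenever $C_1,C_2$ are non-zero effective divisors with $C_1+C_2\in|L|$.

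\begin{bthm}\label{main}
Let $S$ be a smooth projective surface, let $A$ be a very ample divisor and let $\ell\ge1$. Let $L$ be a line bundle on $S$ such that
\begin{itemize}
\item[(a)] $L$ is $\ell$-very ample;
\item[(b)] $L$ is $(\ell+1)$-connected;
\item[(c)] $\dim|L|\ge A\cdot L+\frac14\ell^2+3\ell$.
\end{itemize}
Then, for every ample $H$ and every $\chi$, the tautological homomorphism
$$\TT^k\to H^k(\fM(L,\chi),\QQ)$$
is bijective for all $k<\ell$.
\end{bthm}

Let $\widetilde M(L,\chi)$ be the moduli space in which the determinant is only required to be algebraically equivalent to $L$.

\begin{bcor}\label{main2}
Let $S$ be a smooth projective surface and let $A$ be a very ample divisor. There is a constant $m_0=m_0(S,A)$ with the following property. Suppose that $L-mA$ is nef and that $k<m-m_0$, and let $H$ and $\chi$ be arbitrary.
\begin{itemize}
\item[(i)] If $M(L,\chi)$ consists of stable sheaves, then $b_k(M(L,\chi))=b_k^\infty(S)$.
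\item[(ii)] If $\widetilde M(L,\chi)$ consists of stable sheaves, then $b_k(\widetilde M(L,\chi))=b_k(S^{[n]}\times\Pic^0(S))$ for all $n\ge k$.
\end{itemize}
\end{bcor}

A few words about the hypotheses. Conditions (a), (b) and (c) hold for all sufficiently ample $L$, by Remark \ref{hypo}. The stability assumption in Corollary \ref{main2} holds, for example, when $\gcd(\chi,H\cdot L)=1$. It is not needed in Theorem \ref{main}. We do not claim that the range of degrees is optimal, and we do not treat sheaves of positive rank.

The proof starts from the relative Hilbert schemes of points on the curves of $|L|$, which are also used in \cite{pssz,sz}. Unlike $M(L,\chi)$, they are always local complete intersections, so Lefschetz theorems compute their cohomology. We then view them as spaces of stable pairs and pass from stable pairs to semistable sheaves. This passage is a known device for computing motivic and enumerative invariants \cite{br,cc}, and our two stratifications are modelled on the torsion pairs of \cite{br}. The difficulty is that the strata may have negative codimension. We remove them as in Kirwan's theory \cite{ki}, but with Braden's hyperbolic localization \cite{bra} in place of the Thom isomorphism. As a result, only an Euler characteristic has to be large. A related extension of Kirwan's method, for Borel--Moore homology, appears in \cite{ha}.

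We work over $\mathbb C$, and $S$ is connected. Cohomology is taken in the classical topology with rational coefficients, and the cohomology of a quotient stack $[X/G]$ is $H_G^*(X)$.

\section{Removal of a stratum}

Let $\mathbb G_m$ act on a quasi-projective scheme $X$ carrying a linearized ample line bundle. Let $X^+$ be the disjoint union, over the connected components of the fixed locus $X^0$, of the sets of points whose limit for $t\to0$ lies in that component. Define $X^-$ in the same way using $t\to\infty$. Let $g^\pm:X^\pm\to X$ be the natural maps and $\pi^\pm:X^\pm\to X^0$ the limit maps. Braden's theorem \cite[Thm.~1]{bra} gives
\begin{equation}\label{braden}
R\pi^+_*(g^+)^!\QQ_X\cong R\pi^-_!\QQ_{X^-}.
\end{equation}
The theorem is stated there for weakly equivariant complexes on a normal variety. To get \eqref{braden}, embed $X$ equivariantly as a closed subscheme of an invariant open subset of a projective space, and apply it to the direct image of $\QQ_X$.

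\begin{lemma}\label{remove}
Let $G=GL(V)$ act on a quasi-projective scheme $X$ carrying a linearized ample line bundle. Let $\lambda$ be a one-parameter subgroup, let $P\subseteq G$ be a parabolic subgroup and set $\nu=\dim G/P$. Let $\Sigma\subseteq X$ be a closed invariant subset with a continuous equivariant map $\rho:\Sigma\to G/P$, and let $Y$ be the fibre of $\rho$ over the base point. Suppose that there are a union $Z$ of connected components of the fixed locus of $\lambda$ and an integer $c$ such that:
\begin{itemize}
\item[(i)] $Y=\{x\in X:\lim_{t\to0}\lambda(t)x\in Z\}$, and the limit map $Y\to Z$ is continuous;
\item[(ii)] for each $z\in Z$, the set $\{x\in X:\lim_{t\to\infty}\lambda(t)x=z\}$ is homeomorphic to a complex affine space of dimension at least $\nu+c$.
\end{itemize}
Then $H^k_G(X)\to H^k_G(X\setminus\Sigma)$ is bijective for $k\le2c-2$.
\end{lemma}

\begin{proof}
By (i), $Y$ is the part of $X^+$ lying over $Z$. By (ii) and base change, the restriction of $R\pi^-_!\QQ$ to $Z$ has no cohomology sheaves in degrees less than $2\nu+2c$. Hence \eqref{braden} gives
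\begin{equation}\label{locY}
H^k_Y(X)=0\quad\text{for }k<2\nu+2c .
\end{equation}
Let $i:\Sigma\to X$ be the inclusion and set $\mathcal K=R\rho_*i^!\QQ_X$. A local section of $G\to G/P$ over an open set $U$ identifies $\rho^{-1}(U)$ with $U\times Y$. Under this identification the equivariant complex $i^!\QQ_X$ is pulled back from $Y$. So $\mathcal K$ has locally constant cohomology sheaves on the manifold $G/P$.

The costalk of $\mathcal K$ at the base point has cohomology $H^*_Y(X)$. Therefore the stalks of $\mathcal H^k(\mathcal K)$ are isomorphic to $H^{k+2\nu}_Y(X)$, and they vanish for $k<2c$ by \eqref{locY}. It follows that $H^k_\Sigma(X)=H^k(G/P,\mathcal K)=0$ for $k<2c$. The Leray spectral sequence over $BG$ gives the same vanishing for equivariant cohomology with supports in $\Sigma$. We conclude by the long exact sequence.
\end{proof}

We will also need the following standard form of the Lefschetz theorem.

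\begin{lemma}\label{lef}
Let $W$ be a local complete intersection of pure dimension $w$, and let $f$ be a proper morphism from $W$ to an affine scheme, with fibres of dimension at most $e$. Then $H^k_c(W)=0$ for $k<w-e$.
\end{lemma}

\begin{proof}
The complex $\QQ_W[w]$ is perverse \cite[Thm.~5.1.20]{di}. So $Rf_*\QQ_W[w]$ lies in perverse degrees $\ge-e$ by \cite[4.2.4]{bbd}. On an affine scheme, a perverse sheaf has no compactly supported cohomology in negative degrees \cite[\S4.1]{bbd}.
\end{proof}

We will use without further comment that a morphism of bounded below complexes which is bijective on cohomology sheaves in degrees $\le k$ is bijective on hypercohomology in degrees $\le k$.

\section{The starting parameter space}

For a linear subspace $\Lambda\subseteq|L|$ we set
$$\cC^{[n]}_\Lambda=\{(C,Z)\in\Lambda\times S^{[n]}:Z\subset C\},\qquad \cC^{[n]}=\cC^{[n]}_{|L|}.$$
A \emph{stable pair} is a pure one-dimensional sheaf $F$ with a section whose cokernel has finite length. By \cite[Prop.~B.8]{pt}, $\cC^{[n]}$ is the fine moduli space of stable pairs with $\det F\cong L$ and $\chi(F)=n+\chi(\OO_C)$. The sheaf attached to $(C,Z)$ is $\mathcal Hom_C(I_{Z/C},\OO_C)=\mathcal Ext^1_S(I_{Z/C},\OO_S(-C))$. Thus, if $\cC$, $\cZ$ and $\cF_n$ are the universal curve, subscheme and sheaf, we have
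\begin{equation}\label{chern}
\ch_1(\cF_n)=[\cC],\qquad \ch(\OO_{\cZ})=1-e^{-[\cC]}+e^{-[\cC]}\ch(\cF_n)^\vee ,
\end{equation}
where $^\vee$ changes the sign of $\ch_i$ for $i$ odd.

We record two facts about $\TT$. First, it has $b_2+2$ generators in each positive even degree, $b_1$ in degree one and $2b_1$ in each other odd degree. Comparing with \eqref{stable}, we get
\begin{equation}\label{dimT}
\dim\TT^k=b^\infty_k(S)+b^\infty_{k-2}(S)+b^\infty_{k-4}(S)+\cdots .
\end{equation}
Second, for a family $\cF$ with fixed determinant and Euler characteristic, the K\"unneth components of $\ch(\cF)$ omitted from the list of generators are constants or zero. So the image of $\kappa_\cF$ is the subring generated by all the K\"unneth components. In particular, it does not change when $\cF$ is twisted by a line bundle from $S$.

\begin{lemma}\label{start}
Let $S,A,L$ and $\ell$ be as in Theorem \ref{main}, and let $n\ge\frac14\ell^2+2\ell$. Then $\kappa_{\cF_n}:\TT^k\to H^k(\cC^{[n]})$ is bijective for $k<\ell$.
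\end{lemma}

\begin{proof}
Set $N=\dim|L|$, $a=A\cdot L$ and $e=\ell+\frac14\ell^2$. The proof consists of four claims and an induction on $n$.

\begin{claim}\label{one}
The lemma holds if $n\le N-\ell$.
\end{claim}

\begin{proof}
The fibres of $\cC^{[n]}\to S^{[n]}$ are linear subspaces of $|L|$ of dimension at least $N-n\ge\ell$. By proper base change over $S^{[n]}$, the restriction $H^k(|L|\times S^{[n]})\to H^k(\cC^{[n]})$ is bijective for $k\le2\ell$. Since $n\ge\ell$, it follows from \eqref{dimT} that $b_k(\cC^{[n]})=\dim\TT^k$ for $k<\ell$.

By a theorem of Li, Qin and Wang \cite{lqw}, valid on any smooth projective surface, the K\"unneth components of $\ch(\OO_\cZ)$ generate the ring $H^*(S^{[n]})$. By \eqref{chern}, these components and the hyperplane class of $|L|$ lie in the image of $\kappa_{\cF_n}$. So $\kappa_{\cF_n}$ is surjective, hence bijective, in degrees less than $\ell$.
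\end{proof}

\begin{claim}\label{two}
For every $n$ and every linear subspace $\Lambda\subseteq|L|$:
\begin{itemize}
\item[(i)] $\cC^{[n]}_\Lambda$ is a local complete intersection of pure dimension $n+\dim\Lambda$;
\item[(ii)] $H^k(\cC^{[n]})\to H^k(\cC^{[n]}_\Lambda)$ is bijective for $k<\dim\Lambda$.
\end{itemize}
\end{claim}

\begin{proof}
The subschemes of $S$ of length $j$ supported at a given point form a family of dimension $j-1$ \cite{bri}. So those of length $n$ supported at $p$ distinct, varying points of a curve $C$ form a family of dimension $(n-p)+p=n$. Hence the fibres of $\cC^{[n]}_\Lambda\to\Lambda$ have dimension at most $n$, even over non-reduced curves. On the other hand, $\cC^{[n]}_\Lambda$ is the zero scheme of a section of the rank $n$ bundle $\OO(1)\boxtimes L^{[n]}$ on the smooth variety $\Lambda\times S^{[n]}$. This gives (i).

Now let $\Lambda$ be a hyperplane in a linear subspace $\Lambda'$. Lemma \ref{lef}, applied over the affine space $\Lambda'\setminus\Lambda$, gives $H^k_c(\cC^{[n]}_{\Lambda'}\setminus\cC^{[n]}_\Lambda)=0$ for $k\le\dim\Lambda$. So $H^k(\cC^{[n]}_{\Lambda'})\to H^k(\cC^{[n]}_\Lambda)$ is bijective for $k<\dim\Lambda$. Applying this along a flag from $\Lambda$ to $|L|$ gives (ii).
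\end{proof}

For an integral curve $C$, let $\delta(C)$ be the difference between its arithmetic and geometric genus.

\begin{claim}\label{three}
If $\Lambda\subseteq|L|$ is a general linear subspace of dimension $\ell$, then every $C\in\Lambda$ is integral and has $\delta(C)\le\ell$.
\end{claim}

\begin{proof}
The non-integral curves in $|L|$ form the image of the scheme of pairs $(C_1,C_2)$ of non-zero effective divisors with $C_1+C_2\in|L|$. This scheme is of finite type. Differentiating a product of local equations shows that the differential of the sum map takes values in $H^0(L\otimes I_{C_1\cap C_2})$, modulo the equation of $C_1+C_2$.

The scheme $C_1\cap C_2$ either has positive dimension or has length at least $\ell+1$, by (b). So it imposes at least $\ell+1$ conditions on $|L|$, by (a). By generic smoothness, the non-integral curves have codimension at least $\ell+1$, and $\Lambda$ avoids them.

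By \cite[Prop.~2.1]{kst}, a general $\ell$-dimensional subsystem of an $\ell$-very ample system contains finitely many $\ell$-nodal curves, and its other members are reduced of geometric genus greater than $p_a-\ell$. This gives the bound on $\delta$.
\end{proof}

Fix such a $\Lambda$, and fix an integral curve $D\in|A|$. Since $\dim|A|\le A^2+1$, condition (c) shows that $D\notin|L|$. So $D$ cuts a Cartier divisor of degree $a$ on every $C\in\Lambda$. The rule $I_{Z/C}\mapsto I_{Z/C}(-D)$ then defines a morphism over $\Lambda$
$$\iota:\cC^{[n]}_\Lambda\to\cC^{[n+a]}_\Lambda,\qquad\text{with}\quad\iota^*\cF_{n+a}\cong\cF_n(D).$$

\begin{claim}\label{four}
If $n\ge e+\ell$, then $\iota^*:H^k(\cC^{[n+a]}_\Lambda)\to H^k(\cC^{[n]}_\Lambda)$ is bijective for $k<\ell$.
\end{claim}

\begin{proof}
Let $C\in\Lambda$. We first show that the fibres of the Hilbert--Chow morphisms of $C$ have dimension at most $e$.

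Let $R$ be the local ring of $C$ at a point $x$, let $\widetilde R$ be its normalization and set $\delta_x=\dim\widetilde R/R$. Let $I\subset R$ be an ideal of given colength. There are finitely many possibilities $h\widetilde R$ for $I\widetilde R$, and a general element of $I$ generates $I\widetilde R$. Hence $I=huJ$, where $u\in\widetilde R^*$ and $J$ is an $R$-module with $R\subseteq J\subseteq\widetilde R$. Only the class of $u$ in the $\delta_x$-dimensional group $\widetilde R^*/R^*$ matters, and $J/R$ varies in a Grassmannian of dimension at most $\frac14\delta_x^2$. So the punctual Hilbert schemes at $x$ have dimension at most $\delta_x+\frac14\delta_x^2$. As $\sum_x\delta_x\le\ell$, the bound follows.

Let $p\in C$ be a smooth point and let $j\ge n$. Adding $p$ embeds $C^{[j]}$ in $C^{[j+1]}$ with complement $(C\setminus p)^{[j+1]}$. By Claim \ref{two}(i), this complement is a local complete intersection of pure dimension $j+1$. It is proper over the affine scheme $\operatorname{Sym}^{j+1}(C\setminus p)$. By Lemma \ref{lef}, its compactly supported cohomology vanishes in degrees less than $j+1-e$, and so in degrees at most $\ell$. Therefore $H^k(C^{[j+1]})\to H^k(C^{[j]})$ is bijective for $k<\ell$.

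Now move $D$ in the connected set of members of $|A|$ not containing $C$, until it meets $C$ only at smooth points. This shows that the restriction of $\iota$ to the fibre over $C$ is homotopic to a composition of $a$ such embeddings. So it is bijective on cohomology in degrees less than $\ell$. The claim follows by proper base change over $\Lambda$.
\end{proof}

We can now finish the proof of the lemma by induction on $n$. By Claim \ref{one} we may assume that $n>N-\ell$. Then (c) gives $n-a\ge e+\ell$, so the lemma holds for $n-a$. For $k<\ell$, Claims \ref{two} and \ref{four} give isomorphisms
$$H^k(\cC^{[n]})\cong H^k(\cC^{[n]}_\Lambda)\cong H^k(\cC^{[n-a]}_\Lambda)\cong H^k(\cC^{[n-a]}).$$
They identify the image of $\kappa_{\cF_n}$ with that of $\kappa_{\cF_{n-a}(D)}$, which is the image of $\kappa_{\cF_{n-a}}$. Hence $\kappa_{\cF_n}$ is, in degree $k$, a surjection between spaces of the same dimension.
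\end{proof}

\section{From stable pairs to semistable sheaves}

Replacing $H$ by a multiple does not change semistability, so we assume that $\OO_S(1)=\OO_S(H)$ is very ample. For a one-dimensional sheaf $F$ we write $d(F)=H\cdot c_1(F)$, and its slope is $\chi(F)/d(F)$. In this section $|L|$ contains a non-zero divisor, $\chi>0$, and $\mu=\chi/(H\cdot L)$.

\begin{defi}
Let $\fP$ be the stack of pairs $(F,s)$, where $F$ is a pure one-dimensional sheaf with $\det F\cong L$ and $\chi(F)=\chi$, and $s\in H^0(F)$ is a section, possibly zero, such that
\begin{equation}\label{star}
\text{every non-zero pure one-dimensional quotient of $F/\OO_Ss$ has slope at least $\mu$.}
\end{equation}
Let $\fP^{\rm I}\subseteq\fP$ be the open substack of stable pairs. Let $\fP^{\rm II}\subseteq\fP$ be the open substack where $F$ is semistable.
\end{defi}

Note that \eqref{star} holds for every stable pair, and for every pair with $F$ semistable.

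\begin{lemma}\label{cross}
If $L$ is $c$-connected and $\chi\ge c\ge1$, then both restriction maps
$$H^k(\fP^{\rm I})\longleftarrow H^k(\fP)\longrightarrow H^k(\fP^{\rm II})$$
are bijective for $k\le2c-2$.
\end{lemma}

\begin{proof}
We treat the two maps together, as cases I and II. To a pair $(F,s)$ we attach a saturated subsheaf $F'\subseteq F$, and we set $F''=F/F'$.
\begin{itemize}
\item In case I, $F'$ is the saturation of $\OO_Ss$. A subsheaf of $F$ is called \emph{admissible} if it contains $s$. We order the pairs $(d,\chi')$ lexicographically by $(d,-\chi')$.
\item In case II, $F'$ is the step of the Harder--Narasimhan filtration formed by the factors of slope greater than $\mu$. Every subsheaf of $F$ is called admissible. We order the pairs $(d,\chi')$ lexicographically by $(\mu d-\chi',d)$.
\end{itemize}
For a subsheaf $E\subseteq F$ put $\tau(E)=(d(E),\chi(E))$. We call $\tau(F')$ the \emph{type} of $(F,s)$.

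\begin{claim}\label{min}
$F'$ is the unique admissible subsheaf of $F$ for which $\tau$ is minimal.
\end{claim}

\begin{proof}
In case I, an admissible $E$ has $d(E)\ge d(\OO_Ss)=d(F')$. If equality holds, then $E\subseteq F'$ has finite colength, so $\chi(E)<\chi(F')$ unless $E=F'$.

In case II, put $\varepsilon(E)=\chi(E)-\mu d(E)$. This additive function is positive on non-zero quotients of $F'$ and non-positive on subsheaves of $F''$. Thus $\varepsilon(E)\le\varepsilon(E\cap F')\le\varepsilon(F')$, and equality forces $E\supseteq F'$. In that case $d(E)>d(F')$ unless $E=F'$, because $F'$ is saturated.
\end{proof}

\begin{claim}\label{bounded}
Condition \eqref{star} is open in families. The sheaves $F$, $F'$ and $F''$ attached to the points of $\fP$ form bounded families.
\end{claim}

\begin{proof}
In a family of pairs over a base of finite type, the pure quotients of slope less than $\mu$ have finitely many Hilbert polynomials, by Grothendieck's lemma \cite[Lemma~1.7.9]{hl}. For each such polynomial, the quotients killing $s$ form a closed subscheme of the relative Quot scheme, and its image in the base is closed. Dividing a quotient by its zero-dimensional torsion does not increase the slope. So the union of these images is exactly the locus where \eqref{star} fails.

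Let $(F,s)\in\fP$ and let $E$ be a semistable one-dimensional quotient of $F$. If $s$ maps to zero in $E$, the slope of $E$ is at least $\mu$. Otherwise $E$ contains $\OO_{C'}$ for a non-zero effective divisor $C'$ with $H\cdot C'\le H\cdot L$. There are finitely many numerical classes of such divisors. So the minimal Harder--Narasimhan slope of $F$ is bounded below, and the sheaves $F$ are bounded \cite[Thm.~3.3.7]{hl}.

A non-zero $F'$ has slope at least that of some $\OO_{C'}$ in case I, and greater than $\mu$ in case II. By Grothendieck's lemma, the sheaves $F'$ and $F''$ are bounded too.
\end{proof}

Choose $p$ so that all these sheaves are $p$-regular. Let $V$ be a vector space of dimension $\chi+pH\cdot L$ and set $G=GL(V)$. The data consisting of a quotient $V\otimes\OO_S(-p)\to F$ with the given Hilbert polynomial and a section $s\in H^0(F)$ are parametrized by a scheme which is affine over the Quot scheme. Let $X$ be the locally closed subscheme where $(F,s)\in\fP$ and $V\to H^0(F(p))$ is bijective. Then $X$ is quasi-projective, it carries a $G$-linearized ample line bundle, and $\fP=[X/G]$.

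Let $\tau_1<\dots<\tau_r$ be the types that occur outside $\fP^{\rm I}$ in case I, and outside $\fP^{\rm II}$ in case II. They are all smaller than the type of the points of that open substack. Let $X_i\subseteq X$ be the set of points whose type is not among $\tau_1,\dots,\tau_{i-1}$, and set $\Sigma_i=X_i\setminus X_{i+1}$.

The admissible subsheaves with invariant $\tau_i$ are parametrized by a scheme $R_i$, projective over $X$. By Claim \ref{min}, $X_i$ is the complement of the images of $R_1,\dots,R_{i-1}$, so it is open. By the same claim, $R_i|_{X_i}\to X_i$ is injective with image $\Sigma_i$. Hence $\Sigma_i$ is closed in $X_i$ and homeomorphic to $R_i|_{X_i}$. It is enough to show that Lemma \ref{remove} applies to $\Sigma_i\subseteq X_i$ for each $i$.

Fix $i$ and write $V=V'\oplus V''$, where $\dim V'=h^0(F'(p))$ for pairs of type $\tau_i$. Let $P$ be the stabilizer of $V'$, so that $\nu=\dim V'\dim V''$. The subspace $H^0(F'(p))\subseteq V$ defines an equivariant morphism from $R_i|_{X_i}$ to $G/P$, and so a continuous equivariant map $\rho:\Sigma_i\to G/P$. Let $\lambda$ act on $(V',V'')$ with weights
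$$(0,-1)\ \text{ in case I},\qquad (1,0)\ \text{ in case II}.$$
A fixed point of $\lambda$ is a direct sum of a quotient of $V'\otimes\OO_S(-p)$ and a quotient of $V''\otimes\OO_S(-p)$, with a section of the summand of weight zero. Let $Z$ be the set of fixed points in $X_i$ whose first summand has invariant $\tau_i$. It is a union of connected components of the fixed locus. At a point of $Z$ the two summands are $F'$ and $F''$, by Claim \ref{min}.

\begin{claim}\label{attract}
Condition (i) of Lemma \ref{remove} holds.
\end{claim}

\begin{proof}
Let $x\in X_i$ and let $E\subseteq F$ be the image of $V'\otimes\OO_S(-p)$. The limit of the quotient $F$ for $t\to0$ is $E\oplus F/E$ \cite[Lemma~4.4.3]{hl}. Let $\bar s$ be the image of $s$ in $F/E$. In case II the section converges to $(0,\bar s)$. In case I it converges if and only if $\bar s=0$, and then its limit is $(s,0)$.

If the limit lies in $Z$, then $E$ is admissible with invariant $\tau_i$. So $x\in\Sigma_i$ and $E=F'$. Comparing dimensions gives $V'=H^0(F'(p))$, that is, $x\in Y$.

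Conversely, let $x\in Y$. By $p$-regularity, $E=F'$ and $V''\cong H^0(F''(p))$. So the limit exists and has sheaf $F'\oplus F''$, which is pure with determinant $L$. In case I, the cokernel of its section is $F''$ up to zero-dimensional torsion, and $F''$ is a quotient of $F/\OO_Ss$. In case II, the cokernel is the direct sum of $F'$, whose Harder--Narasimhan slopes exceed $\mu$, and a quotient of $F/\OO_Ss$. In both cases the limit satisfies \eqref{star} and has type $\tau_i$, so it lies in $Z$.

Finally, $F'$ and $F''$ form flat families over $R_i|_{X_i}$, so the limit map is continuous.
\end{proof}

\begin{claim}\label{repel}
Condition (ii) of Lemma \ref{remove} holds.
\end{claim}

\begin{proof}
Let $z\in Z$ have section $s$ and summands
$$F'=(V'\otimes\OO_S(-p))/K',\qquad F''=(V''\otimes\OO_S(-p))/K''.$$
A quotient with kernel $K$ tends to $F'\oplus F''$ for $t\to\infty$ if and only if $K\cap(V''\otimes\OO_S(-p))=K''$ and the projection of $K$ to $V'\otimes\OO_S(-p)$ is $K'$. These kernels are the graphs of the elements $\theta\in\Hom(K',F'')$. The resulting map from $\Hom(K',F'')$ to the set of such quotients is a bijective equivariant morphism of affine cones. Hence it is finite, and a homeomorphism. The quotient attached to $\theta$ is an extension
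$$0\to F''\to F_\theta\to F'\to0 .$$
Every point tending to $z$ has determinant $L$. It therefore lies in $X_i$, because the other conditions defining $X_i$ are open and invariant.

Since $H^1(F''(p))=0$, there is an exact sequence
$$0\to\Hom(F',F'')\to\Hom(V',V'')\to\Hom(K',F'')\to\Ext^1(F',F'')\to0 .$$
Riemann--Roch gives $\chi(F',F'')=-c_1(F')\cdot c_1(F'')$, and so
\begin{equation}\label{hom}
\dim\Hom(K',F'')=\nu+c_1(F')\cdot c_1(F'')+\dim\Ext^2(F',F'')\ge\nu+c_1(F')\cdot c_1(F'').
\end{equation}

In case II, the only section of $F_\theta$ that tends to $s\in H^0(F'')$ is $s$ itself. So the set of points tending to $z$ is $\Hom(K',F'')$. Both $F'$ and $F''$ are non-zero, and their Fitting supports add up to a member of $|L|$. Thus $c_1(F')\cdot c_1(F'')\ge c$, and we conclude by \eqref{hom}.

In case I, the sections of $F_\theta$ that tend to $s\in H^0(F')$ are the liftings of $s$. Let $\partial s\in H^1(K')$ be the coboundary of $s$. A lifting exists exactly when $\theta$ lies in the kernel $W$ of the linear map
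$$\Hom(K',F'')\to H^1(F''),\qquad\theta\mapsto\theta_*(\partial s).$$
Over the affine space $W$, the section $s$ lifts to the universal extension. So the set of points tending to $z$ is $W\times H^0(F'')$. By \eqref{hom}, its dimension is at least
$$\nu+c_1(F')\cdot c_1(F'')+\chi(F'').$$
Here $F''\ne0$, and $\chi(F'')>0$ by \eqref{star}. If $F'\ne0$, then $c_1(F')\cdot c_1(F'')\ge c$ as before. If $F'=0$, then $\chi(F'')=\chi\ge c$.
\end{proof}

By Lemma \ref{remove}, each map $H^k_G(X_i)\to H^k_G(X_{i+1})$ is bijective for $k\le2c-2$. The stack $[X_{r+1}/G]$ is $\fP^{\rm I}$ in case I and $\fP^{\rm II}$ in case II. This proves Lemma \ref{cross}.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main}]
Twisting by $H$ identifies $\fM(L,\chi)$ with $\fM(L,\chi+H\cdot L)$ and preserves the image of the tautological homomorphism. So we may assume that $\chi\ge\ell+1$ and that $n:=\chi-\chi(\OO_C)\ge\frac14\ell^2+2\ell$, where $C\in|L|$.

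We have $\fP^{\rm I}=\cC^{[n]}$. Scaling the section to zero is a $G$-equivariant deformation retraction, so forgetting the section gives $H^*(\fM(L,\chi))\cong H^*(\fP^{\rm II})$. By (b), Lemma \ref{cross} applies with $c=\ell+1$. For $k\le2\ell$ we obtain
$$H^k(\fM(L,\chi))\cong H^k(\fP^{\rm II})\cong H^k(\fP)\cong H^k(\cC^{[n]}).$$
Each isomorphism is induced by a morphism compatible with the universal sheaves, so it commutes with the tautological homomorphisms. The theorem now follows from Lemma \ref{start}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main2}]
Take $m_0$ as in Remark \ref{hypo} below and set $\ell=m-m_0$. Then Theorem \ref{main} applies to every line bundle numerically equivalent to $L$.

(i) As all sheaves are stable, $\fM(L,\chi)\to M(L,\chi)$ is a $\mathbb G_m$-gerbe. The determinant of the cohomology of a high twist of the universal sheaf has non-zero weight. So its first Chern class $t$ generates the cohomology of each fibre $B\mathbb G_m$. By Leray--Hirsch, $H^*(\fM(L,\chi))=H^*(M(L,\chi))[t]$. Now compare with Theorem \ref{main} and \eqref{dimT}.

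(ii) Let $\widetilde\fM$ be the corresponding stack and let $B\cong\Pic^0(S)$ be the component of $\Pic(S)$ containing $L$. The determinant map $f:\widetilde\fM\to B$ is a $\mathbb G_m$-gerbe followed by a proper morphism. So the stalks of $R^kf_*\QQ$ are the cohomology groups of its fibres.

The tautological classes are defined on all of $\widetilde\fM$, and they give a morphism $\bigoplus_k\TT^k\otimes\QQ_B[-k]\to Rf_*\QQ$. By Theorem \ref{main}, it is bijective on cohomology sheaves in degrees less than $\ell$. Hence $H^*(\widetilde\fM)\cong\TT\otimes H^*(B)$ in these degrees, and we conclude as in (i).
\end{proof}

\begin{remark}\label{hypo}
There is a constant $m_0=m_0(S,A)$ such that (a), (b) and (c) hold whenever $L-mA$ is nef and $1\le\ell\le m-m_0$.
\end{remark}

\begin{proof}
Choose $m_1\ge2$ so that $(m_1-2)A-K_S$ is ample, and suppose that $1\le\ell\le m-m_1$. By Kodaira vanishing, $L-\ell A$ is $0$-regular with respect to $A$, hence globally generated. As $\ell A$ is $\ell$-very ample, so is $L$. This is (a).

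We have $L^2\ge m\,A\cdot L\ge m^2$. Let $C_1+C_2\in|L|$ with $C_1,C_2$ non-zero and effective, numbered so that $x:=L\cdot C_1\le\frac12L^2$. Then $x\ge m$, and the Hodge index theorem gives
$$C_1\cdot C_2=x-C_1^2\ge x-\frac{x^2}{L^2}\ge m-\frac{m^2}{L^2}\ge m-1\ge\ell+1 .$$
This is (b).

Finally, by Kodaira vanishing and Riemann--Roch,
$$\dim|L|-A\cdot L=\tfrac12L\cdot(L-K_S-2A)+\chi(\OO_S)-1\ge\tfrac12m(m-m_1)+\chi(\OO_S)-1 .$$
Choose $m_0\ge m_1$ so that the right-hand side is at least $\frac14m^2+3m$ for all $m\ge m_0$. Then (c) holds.
\end{proof}

\begin{remark}
Taking $k=0$ in Theorem \ref{main} shows that $M(L,\chi)$ is connected for all $H$ and $\chi$ as soon as (a), (b) and (c) hold with $\ell=1$. Strictly semistable sheaves are allowed here.
\end{remark}

\section{Examples}

We illustrate the results on three classes of surfaces.

\subsection{Surfaces in $\PP^3$}\label{hyp}
Let $S\subset\PP^3$ be a smooth surface of degree $d\ge6$. Let $A=H$ be a plane section, let $L=\OO_S(mA)$ with $m>d-4$, and suppose that $\gcd(\chi,md)=1$.

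The line bundles on smooth curves of $|L|$ form a non-empty open subset of $M(L,\chi)$, of dimension
$$\dim|L|+p_a(L)=m^2d+\chi(\OO_S).$$
The stable bundles of rank $m$ and Euler characteristic $\chi$ on a smooth plane section also belong to $M(L,\chi)$. They depend on $\frac12m^2d(d-3)+1$ parameters. So for large $m$ the moduli space is reducible, and its dimension exceeds that of the locus of line bundles by a multiple of $m^2$, up to a constant. Nevertheless Corollary \ref{main2} applies. For a sextic we have $b_2=106$, and for large $m$ the Betti numbers of $M(L,\chi)$ begin with
$$1,\quad0,\quad107,\quad0,\quad5886 .$$

\subsection{Irregular surfaces}
Let $S$ have irregularity $q$ and any Kodaira dimension. If $L$ is sufficiently ample and $\gcd(\chi,H\cdot L)=1$, then Corollary \ref{main2} gives
$$b_1(M(L,\chi))=2q,\qquad b_2(M(L,\chi))=b_2+1+q(2q-1),\qquad b_1(\widetilde M(L,\chi))=4q .$$

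\subsection{The projective plane}
Let $S=\PP^2$, let $A$ be a line and let $L=\OO_{\PP^2}(d)$ with $d\ge3$. Then (a), (b) and (c) hold with $\ell=d-2$, so Theorem \ref{main} applies in degrees $k\le d-3$. In this case the conclusion was already known for $\gcd(d,\chi)=1$, in a range about twice as long \cite{yu,ps}.

\begin{thebibliography}{PSSZ}

\bibitem[BBD]{bbd} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bra]{bra} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[Bri]{bri} J.~Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\mathbb C\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem[Brd]{br} T.~Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. 24 (2011).

\bibitem[CC]{cc} J.~Choi, K.~Chung, \emph{Moduli spaces of $\alpha$-stable pairs and wall-crossing on $\PP^2$}, J. Math. Soc. Japan 68 (2016).

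\bibitem[CW]{cw} I.~Coskun, M.~Woolf, \emph{The stable cohomology of moduli spaces of sheaves on surfaces}, J. Differential Geom. 121 (2022).

\bibitem[D]{di} A.~Dimca, \emph{Sheaves in topology}, Springer, 2004.

\bibitem[G]{go} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990).

\bibitem[Ha]{ha} D.~Halpern-Leistner, \emph{Remarks on $\Theta$-stratifications and derived categories}, preprint (2015).

\bibitem[HL]{hl} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge Univ. Press, 2010.

\bibitem[K]{ki} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.

\bibitem[KST]{kst} M.~Kool, V.~Shende, R.~P.~Thomas, \emph{A short proof of the G\"ottsche conjecture}, Geom. Topol. 15 (2011).

\bibitem[LQW]{lqw} W.-P.~Li, Z.~Qin, W.~Wang, \emph{Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. 324 (2002).

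\bibitem[PT]{pt} R.~Pandharipande, R.~P.~Thomas, \emph{Stable pairs and BPS invariants}, J. Amer. Math. Soc. 23 (2010).

\bibitem[PS]{ps} W.~Pi, J.~Shen, \emph{Generators for the cohomology ring of the moduli of one-dimensional sheaves on $\PP^2$}, Algebr. Geom. 10 (2023).

\bibitem[PSSZ]{pssz} W.~Pi, J.~Shen, F.~Si, F.~Zhang, \emph{Cohomological stabilization, perverse filtrations, and refined BPS invariants for del Pezzo surfaces}, preprint (2024).

\bibitem[SZ]{sz} F.~Si, F.~Zhang, \emph{Stabilization of intersection Betti numbers for moduli spaces of one-dimensional sheaves on surfaces}, preprint (2025).

\bibitem[Y]{yu} Y.~Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, Sci. China Math. 66 (2023).

\end{thebibliography}

\end{document}
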